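\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\td}{\tilde d}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Hm}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Ms}{\mathbf M}
\newcommand{\Eh}{\mathfrak E^{1,p}_{\mathrm{het}}}
\newcommand{\Ed}{\mathfrak E^{1,p}_{\mathrm{disp}}}
\newcommand{\Er}{\mathfrak E^{1,p}_{\mathrm{rel}}}
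\newcommand{\eps}{\varepsilon}
\newcommand{\ins}{\mathbin{\#}}
\DeclareMathOperator{\dist}{dist}

\title{Heterotopic energy and minimal connections for Sobolev mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58D15 (46E35, 49Q15, 55S35)}

\begin{document}

\begin{abstract}
The heterotopic energy is the least limiting $p$-energy of smooth mappings that lie in a prescribed homotopy class and converge almost everywhere to a given mapping. We compute it for every integer $p$ up to the dimension of the domain, every closed target manifold and every Sobolev mapping. It exceeds the Sobolev energy by the least mass of a rectifiable chain of codimension $p$ that connects the mapping to the homotopy class. For $p\ge2$, the chain has local coefficients in the $p$-th homotopy group of the target, normed by the energy of bubbles. Detaille and Van Schaftingen had treated continuous mappings when $p$ is the dimension. We also obtain an exact formula for the relaxed energy and a characterization of the weak limits of smooth mappings, with no topological assumption on the target.
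\end{abstract}
\maketitle

\section{Introduction}

Let $\N$ be a closed connected Riemannian manifold. Let $\M$ be either a closed connected Riemannian manifold of dimension $m$, or the closure of a bounded connected Lipschitz open subset of $\R^m$. For $u\in W^{1,p}(\M,\N)$ and $v\in C^\infty(\M,\N)$, we study the \emph{heterotopic energy}
\[
\Eh(u,v):=\inf\Bigl\{\liminf_{j\to\infty}\int_\M|Dv_j|^p \Bigm| v_j\in C^\infty(\M,\N)\text{ is homotopic to }v,\ v_j\to u\text{ a.e.}\Bigr\}.
\]
The same infimum without the homotopy constraint is the \emph{relaxed energy} $\Er(u)$ of Bethuel, Brezis and Coron \cite{BBC}. It is finite exactly when $u$ is an almost everywhere limit of smooth mappings with bounded energy.

Detaille and Van Schaftingen \cite{DVS} introduced the heterotopic energy for closed $\M$ and $p=m$. They proved that, for continuous $u$, it is the sum of $\int_\M|Du|^m$ and the least energy of a bubble whose insertion in $u$ gives a mapping homotopic to $v$. Their result has since been used to compute distances between homotopy classes \cite{FI}. When $p>m$ or $p$ is not an integer, topology does not force energy to concentrate, and the theory of \cite{White88,Bethuel91,HL} applies. Our goal is to treat all the integers $p\le m$ and all Sobolev mappings.

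We first describe the competitors, for $p\ge2$. A class $\sigma\in\pi_p(\N)$ has a topological energy
\[
|\sigma|:=\inf\Bigl\{\int_{\Sp^p}|Df|^p\Bigm| f\in\sigma\Bigr\}.
\]
If $p<m$, a bubble at one point of $\M$ costs nothing. What costs energy is to insert a bubble of class $\theta(x)$ in the normal disk at each point $x$ of a set $\Sigma$ of dimension $m-p$. The expected price is the \emph{mass} of the chain $T=(\Sigma,\theta)$,
\[
\Ms(T):=\int_\Sigma|\theta|\,d\Hm^{m-p}.
\]
The bubbles must both cancel the singularities of $u$ and produce the homotopy class of $v$. We say that $T$ \emph{connects} $u$ to $v$ if, on a generic $p$-dimensional complex in $\M$, inserting in $u$ the bubbles of $T$ met by the complex gives a mapping homotopic to $v$ (Definition~\ref{def:connection}). The \emph{disparity energy} is
\begin{equation}\label{eq:disp}
\Ed(u,v):=\inf\{\Ms(T)\mid T\text{ is a rectifiable chain connecting $u$ to $v$}\}.
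\end{equation}
For $p=1$, the role of $T$ is played by the jump of a lifting of $u$ to the universal covering; see \eqref{eq:disp1}.

\begin{theorem}\label{thm:main}
Let $p\in\{1,\dots,m\}$, with $p<m$ if $\M$ has a boundary. For every $u\in W^{1,p}(\M,\N)$ and every $v\in C^\infty(\M,\N)$,
\[
\Eh(u,v)=\int_\M|Du|^p+\Ed(u,v).
\]
\end{theorem}

When $p=m\ge2$, a chain is a finite collection of bubbles. These can be merged into one without increasing the mass \cite[\S4.3]{DVS}, and we recover \cite[Theorem 1.1]{DVS}. The finiteness criterion of that theorem extends as follows.

\begin{corollary}\label{cor:finite}
Let $\M$ be closed, $2\le p\le m$, and let $u\in W^{1,p}(\M,\N)$ be continuous. Then $\Eh(u,v)<\infty$ if and only if $u$ and $v$ are homotopic on the $(p-1)$-skeleton of a triangulation of $\M$.
\end{corollary}

The necessity in Corollary~\ref{cor:finite} goes back to \cite{White88}. For discontinuous $u$, finiteness is not a purely topological matter: there are analytical obstructions to weak approximation \cite{Bethuel20,DVS2}. Our second result identifies them exactly.

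\begin{theorem}\label{thm:relaxed}
Under the assumptions of Theorem~\ref{thm:main},
\[
\Er(u)=\inf_{v\in C^\infty(\M,\N)}\Eh(u,v)=\int_\M|Du|^p+\inf_{v\in C^\infty(\M,\N)}\Ed(u,v).
\]
In particular, for $p\ge2$, the mapping $u$ is a weak limit of a sequence of smooth mappings if and only if some rectifiable chain of finite mass connects it to a smooth mapping.
\end{theorem}

For instance, if $p=3$ and $\N=\Sp^2$, the class of Hopf invariant $k$ has an energy comparable to $|k|^{3/4}$ \cite{Riviere}. Theorem~\ref{thm:relaxed} then expresses the relaxed energy of every mapping through a branched transport problem. This problem governs Bethuel's counterexample \cite{Bethuel20}, where it arises for mappings with finitely many singularities.

Exact formulas were known for special targets. The model is $W^{1,2}(\mathbb B^3,\Sp^2)$ \cite{BCL,BBC}. Cartesian currents \cite{GMS} give formulas for $p=2$ under homological assumptions on $\N$ \cite{GM05,GMM}, for $\N=\Sp^p$ \cite{Mucci}, and for $p=1$ when $\pi_1(\N)$ is abelian \cite{GM06}. Connections with coefficients in $\pi_p(\N)$ appear in \cite{PR}. Hardt and Rivière \cite{HR03,HR08} proved that the rational homotopy singularities of a weak limit are connected by a rectifiable scan.

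The closest work is by Canevari and Orlandi \cite{CO26}. They consider Lipschitz domains of dimension $p+1$ and targets for which $\pi_1(\N)$ acts trivially on $\pi_p(\N)$. They bound $\Er(u)$ from both sides, up to constants, using a lower semicontinuous envelope of the flat norm of the singular set. They leave open whether the flat norm itself is finite for every weak limit, how to estimate $\Er(u)-\int|Du|^p$, and what happens in higher dimensions or for a nontrivial action. Theorem~\ref{thm:relaxed} gives an identity for this difference in all these cases, and Remark~\ref{rem:CO} answers the first question. We do not claim that the infimum in \eqref{eq:disp} is attained.

The upper estimate combines known constructions: good and bad cubes \cite{Bethuel91}, dipoles \cite{BCL}, opening \cite{BL}, and the removal of singularities of high codimension \cite{White86,HL}. The lower estimate meets two obstacles. First, the singular set of $u$ is not known beforehand to be a flat chain, so that the compactness and rectifiability theorems for flat chains do not apply. Instead we compare the bubbles on neighbouring $p$-dimensional cubes, in the spirit of \cite{HR03}, and prove their rectifiability directly (Theorem~\ref{thm:bubbling}). Second, when $\pi_1(\N)$ is infinite, infinitely many classes may have the same energy, and the classes of the bubbles need not converge. We let the coefficients be \emph{sequences} of classes, and return to $\pi_p(\N)$ by a telescoping argument (Proposition~\ref{prop:telescope}).

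\section{Connections between Sobolev mappings}

\subsection{Liftings and bubbles}

Until Section~\ref{sec:one} we assume $p\ge2$, unless stated otherwise. We embed $\N$ isometrically in $\R^\nu$ and denote by $\Pi_\N$ the nearest-point retraction. The universal covering of $\N$ is $\tN$, with geodesic distance $\td$. If $\M$ is closed, we embed it isometrically in $\R^n$, and $\Pi\colon\Omega\to\M$ is the nearest-point retraction of a thin tubular neighbourhood. Otherwise $n=m$, $\Omega$ is the interior of $\M$, and $\Pi$ is the identity. In both cases
\[
d:=n-p\ge1.
\]

A $W^{1,p}$ mapping from a ball to $\N$ has a $W^{1,p}$ lifting to $\tN$, unique up to a deck transformation \cite{BC}. The local liftings of $u$ therefore define a flat bundle $E_u$ with fibre $\tN$, together with a section that we still call $u$. Every section projects to a mapping into $\N$. Over a simply connected set, a section is just a mapping into $\tN$. We write $f\cong g$ for a homotopy of sections, and $f\simeq g$ for a homotopy of mappings into $\N$. Sections \emph{converge strongly} if their projections converge in $W^{1,p}$ and their distance $\td$ to the limit tends to $0$ in $L^p$.

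The groups $\pi_p$ of the fibres form a local system $\G$, whose fibre is the countable abelian group $G=\pi_p(\tN)=\pi_p(\N)$. By \cite[\S4.2]{DVS}, $|\cdot|$ is a norm on $G$, invariant under deck transformations, and it has a \emph{gap} $\eta>0$:
\begin{equation}\label{eq:gap}
|\sigma|<\eta\quad\Longrightarrow\quad\sigma=0.
\end{equation}
Moreover, $|\sigma|$ is also the infimum of the energies of the Lipschitz mappings $\mathbb B^p\to\tN$ that represent $\sigma$ and take any prescribed constant value on $\partial\mathbb B^p$.

A \emph{$p$-complex} $K$ is a finite complex of convex cells of dimension at most $p$. We use two standard facts about sections over $K$.

The first is from obstruction theory \cite[Part III]{Steenrod}. Two sections that agree on $K^{p-1}$ have a \emph{difference cochain} in $C^p(K;\G)$. Its value on a cell is the class of the sphere that they form there. Given a section $f$ and a cochain $c$, there is a section $f\ins c$ whose difference with $f$ is $c$. Its homotopy class depends only on the homotopy class of $f$ and the cohomology class of $c$. This defines an action of $H^p(K;\G)$ on homotopy classes of sections, which commutes with pull-backs by mappings between $p$-complexes.

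The second concerns $W^{1,p}(K)$, the space of sections that are $W^{1,p}$ on each cell with matching traces \cite{White88}, \cite[\S\S3--4]{HL}. Such a section is continuous on $K^{p-1}$ and is a strong limit of Lipschitz sections. All Lipschitz sections close enough to it are homotopic, through homotopies that are uniformly small on $K^{p-1}$. Hence homotopy classes, difference cochains and $f\ins c$ make sense in $W^{1,p}(K)$ and are stable under strong convergence. If $\gamma\colon K\to\R^n$ is smooth on each cell and $U$ is a $W^{1,p}$ section over $\Omega$, then $U\circ(\gamma+h)\in W^{1,p}(K)$ for almost every $h$ such that $\gamma(K)+h\subset\Omega$. Strong convergence passes to almost every such $h$ along a subsequence.

\begin{lemma}\label{lem:lift}
Let $p\ge1$ and let $\Omega$ be any connected open set with finitely generated fundamental group. Let $V_j\colon\Omega\to\N$ be Lipschitz mappings with bounded $p$-energy that converge almost everywhere to $U$. Along a subsequence, the bundles $E_{V_j}$ can be identified with a single bundle $E$, in such a way that the sections $V_j$ converge in $L^p_{\mathrm{loc}}$ to a section that projects to $U$. If $p=1$, this section has bounded variation. If $p\ge2$, then $E=E_U$ and the limit is the section $U$.
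\end{lemma}

\begin{proof}
Lift $V_j$ to $\widetilde V_j\colon\widetilde\Omega\to\tN$. Since $\N$ is compact, we can choose the liftings so that their distances to a fixed point have bounded medians on a fixed ball. By the Poincaré inequality and the Rellich theorem, a subsequence converges in $L^p_{\mathrm{loc}}$ and almost everywhere. For $\alpha\in\pi_1(\Omega)$ we have $\widetilde V_j\circ\alpha=\rho_j(\alpha)\widetilde V_j$, where $\rho_j(\alpha)$ is a deck transformation. Deck transformations act freely and properly discontinuously, so $\rho_j(\alpha)$ is eventually constant. Applying this to finitely many generators, we see that $\rho_j$ is eventually constant. The last assertion follows from the uniqueness of liftings.
\end{proof}

\subsection{Chains and connections}

A \emph{chain} $T=(\Sigma,\theta)$ consists of a countably rectifiable set $\Sigma$ of codimension $p$ and a measurable multiplicity $\theta$, with finite mass. For almost every $x\in\Sigma$ and each orientation of the normal space, $\theta(x)$ is an element of $\G_x$, which changes sign with the orientation. Chains form a complete normed group. We write $\Ms_\kappa(T)$ for the integral of $\kappa|\theta|$ over $\Sigma$.

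Let $T$ be a chain in $\M$, let $\gamma\colon K\to\R^n$ be smooth on each cell, and set $\gamma_h:=\Pi\circ(\gamma+h)$. We apply the area formula to $(x,y)\in\Pi^{-1}(\Sigma)\times K\mapsto x-\gamma(y)$ and use \eqref{eq:gap}. For almost every $h$ such that $\gamma(K)+h\subset\Omega$, the mapping $\gamma_h$ meets $\{\theta\ne0\}$ transversally, at finitely many interior points of $p$-cells. Adding the oriented multiplicities on each cell gives a cochain $T\cdot\gamma_h$, and
\begin{equation}\label{eq:count}
\int\sum_{F}|(T\cdot\gamma_h)(F)|\,dh\le C_\gamma\Ms(T).
\end{equation}

\begin{definition}\label{def:connection}
A chain $T$ in $\M$ \emph{connects} $u$ to $v$ if, for every $p$-complex $K$, every $\gamma\colon K\to\R^n$ that is smooth on each cell, and almost every $h$ such that $\gamma(K)+h\subset\Omega$,
\[
(u\circ\gamma_h)\ins(T\cdot\gamma_h)\simeq v\circ\gamma_h .
\]
\end{definition}

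A polyhedral chain $A$ in an open set $\Omega'\subset\R^n$ has dimension $d$. By intersection, it defines a class in $H^p(\Omega'\setminus\operatorname{spt}\partial A;\G)$. We write $A\sim A'$ if $A-A'$ coincides in $\Omega'$ with the boundary of a polyhedral chain of dimension $d+1$. In that case $A$ and $A'$ define the same class.

Let $S$ be a finite union of simplices of dimension at most $d-1$. A section $w$ is \emph{nice off $S$} if it is locally Lipschitz outside $S$ and $|Dw|\le C/\dist(\cdot,S)$. When $S$ contains $\Omega'\cap\operatorname{spt}\partial A$, we say that $w\ins A\simeq V$ \emph{off $S$} if this holds after pull-back by every mapping from a $p$-complex into $\Omega'\setminus S$. The relation $w\ins A\cong V$ off $S$ is defined in the same way.

\subsection{Passing to a tubular neighbourhood}

The next lemma lets us work in $\R^n$ without losing sharp constants. Expectations are denoted by $\E$.

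\begin{lemma}\label{lem:tube}
Let $\M$ be closed, $p\ge1$ and $\delta>0$. There are a nonnegative $\kappa\in C_c(\Omega)$ and a bounded random vector $a$ with a smooth density, such that $\Psi_a:=(\Pi|_{\M+a})^{-1}\colon\M\to\Omega$ is well defined and the following holds.
\begin{enumerate}
\item[(i)] The ratios $\int_\Omega\kappa|D(f\circ\Pi)|^p/\int_\M|Df|^p$ and $\Ms_\kappa(\Pi^{-1}T)/\Ms(T)$ always lie in $[1-\delta,1+\delta]$.
\item[(ii)] For $g\ge0$, for Sobolev mappings $W$ and for polyhedral chains $A$ in $\Omega$,
\begin{gather*}
\E\int_\M g\circ\Psi_a\le(1+\delta)\int_\Omega\kappa g,\qquad
\E\int_\M|D(W\circ\Psi_a)|^p\le(1+\delta)\int_\Omega\kappa|DW|^p,\\
\E\,\Ms(\Psi_a^{-1}A)\le(1+\delta)\Ms_\kappa(A).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ have density $\phi_r=r^{-n}\phi(\cdot/r)$, where $\phi$ is a mollifier, and set $\kappa(x):=\int_\M\phi_r(x-y)\,dy$. As $r\to0$, the integrals of $\kappa$ over the fibres of $\Pi$ tend uniformly to $1$. So do the singular values of $D\Psi_a$, and the nonzero singular values of $D\Pi$ on $\operatorname{spt}\kappa$. Thus (i) follows from the coarea formula. The first two inequalities in (ii) follow from $\E\int_{\M+a}g=\int\kappa g$.

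For the last one, apply the coarea formula to $(x,y)\in A\times\M\mapsto x-y$. The Jacobian is at most $2^{(m-p)/2}$, and the fibre over $a$ is a copy of $A\cap(\M+a)$ dilated by $\sqrt2$. Hence $\E\,\Ms(A\cap(\M+a))\le\Ms_\kappa(A)$.
\end{proof}

\section{Approximation on grids}

In this section $\Omega'\Subset\Omega$ are bounded open subsets of $\R^n$, and $U$ is a $W^{1,p}$ section of a flat bundle over $\Omega$. A \emph{weight} $\kappa$ is either a bounded nonnegative continuous function, or the indicator function of a Lipschitz open set $D\Subset\Omega$.

For small $\eps>0$ and $h$ uniformly distributed in $[0,\eps)^n$, the \emph{grid} $\K$ consists of the $n$-cubes of the lattice $h+\eps\mathbb Z^n$ that meet $\overline{\Omega'}$, with their faces. Let $S_\K$ be the dual skeleton of dimension $d-1$. The complement of $S_\K$ in the union of the cubes retracts by deformation onto $\K^p$. For a chain $T$ in $\Omega$, let $T\cdot\K$ be its intersection cochain on $\K^p$, and let
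\[
P_\K T:=\sum_{Q}(T\cdot Q)\,Q^*,
\]
where $Q$ runs over the $p$-cubes of $\K$ and $Q^*$ is the dual $d$-cube.

We first approximate chains. Here $\G$ may be any local system of countable normed abelian groups with a gap.

\begin{lemma}\label{lem:deform}
For every chain $T$, every weight $\kappa$ and every $\delta>0$, there is a polyhedral chain $A$ with $\Ms_\kappa(A)\le\Ms_\kappa(T)+\delta$ and the following property. For every small $\eps$, with probability at least $3/4$, there is a polyhedral chain $R$ such that
\[
P_\K T\sim A+R\ \text{ in }\Omega',\qquad\Ms(R)\le\delta .
\]
\end{lemma}

\begin{proof}
The area formula gives
\begin{equation}\label{eq:Pmass}
\E\,\Ms(P_\K T)\le C\,\Ms(T).
\end{equation}
We can therefore discard a part of $T$ of small mass and assume that $T=\sum_i\sigma_iD_i$ is a finite sum. Here the $D_i$ are rectifiable currents of multiplicity one, carried by disjoint compact sets. Each lies in a small ball of $\Omega$, over which $\G$ is trivial.

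By \cite[4.2.20--4.2.22]{Federer}, we can write $D_i=A_i+\partial B_i+R_i$ in this ball, with $B_i$ and $R_i$ rectifiable. The integral polyhedral chain $A_i$ lies as close to $\operatorname{spt}D_i$ as we wish, and both $\Ms(R_i)$ and $(\Ms(A_i)-\Ms(D_i))_+$ are as small as we wish. If $\kappa$ is continuous and the balls are small, then $A:=\sum\sigma_iA_i$ has the required weighted mass. If $\kappa=\mathbf 1_D$, we arrange that each $D_i$ lies in $D$, in $\partial D$ or outside $\overline D$. Before approximating those in $\partial D$, we translate them slightly out of $\overline D$. This is possible because $D$ is Lipschitz, and it is a small change in the flat norm.

We now use the deformation theorem in the averaged form of \cite[\S\S1--2]{White99}. For almost every $h$, the operator $P_\K$ commutes with $\partial$, and $P_\K A_i=A_i+\partial H_i+H_i'$, where $H_i$ and $H_i'$ are polyhedral and $\E\,\Ms(H_i')\le C\eps\Ms(\partial A_i)$. Thus $P_\K T\sim A+\sum\sigma_i(H_i'+P_\K R_i)$. We conclude by \eqref{eq:Pmass} and Markov's inequality.
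\end{proof}

The next lemma is a variant of the density theorem of \cite{Bethuel91,HL} that keeps track of the homotopy class on the grid. Interpolation on randomly translated grids comes from \cite{VS14}.

\begin{lemma}\label{lem:nice}
Let $\delta>0$. With probability tending to $1$ as $\eps\to0$, there is a section $w$ over $\K$ that is nice off $S_\K$, satisfies $w\cong U$ on $\K^p$, and
\[
\int_{\Omega'}|Dw-DU|^p+\td(w,U)^p\le\delta .
\]
\end{lemma}

\begin{proof}
For a face $F$ of $\K$, set
\[
e(F):=\eps^p\sum_{F'\subseteq F,\ \dim F'\ge1}\ \fint_{F'}|DU|^p .
\]
Fix a small $\eta_0>0$. Call $F$ \emph{good} if $e(F)\le\eta_0$, and \emph{bad} otherwise. Faces of good faces are good. Let $IU$ be the multiaffine interpolation in $\R^\nu$ of the values of $U$ at the vertices. On good faces, let $w$ be the lifting of $\Pi_\N\circ IU$ that agrees with $U$ at the vertices.

Let $f\cong U$ be a Lipschitz section that approximates $U$ in $W^{1,p}(\K^p)$. Since $\K$ is fixed, the errors due to $f-U$ are as small as we wish, and we omit them. We construct a homotopy $H$ on $\K^p\times[0,\eps]$ from $f$ to $w$, by induction on the faces.
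\begin{itemize}
\item On a good face of dimension at most $p-1$, the oscillation of $U$ is at most $Ce(F)^{1/p}$ by Morrey's inequality. We let $H$ be the projection by $\Pi_\N$ of the affine homotopy from $f$ to $IU$.
\item On a bad face $F$ of dimension at most $p$, we compose $H$ with the radial retraction of $F\times[0,\eps]$ onto $F\times\{0\}\cup\partial F\times[0,\eps]$. We then define $w:=H(\cdot,\eps)$ on $F$.
\end{itemize}
In both cases, the means of $\eps^p|DH|^p$ on $F\times[0,\eps]$ and of $\eps^p|Dw|^p$ on $F$ are at most $Ce(F)$. On a good $p$-face, $H$ is now defined on the sphere $\partial(F\times[0,\eps])$, with energy at most $C\eta_0$. It extends by \eqref{eq:gap} if $\eta_0$ is small. Thus $w\cong U$ on $\K^p$.

On bad faces of dimension greater than $p$, we extend $w$ homogeneously from the centre. Then $w$ is nice off $S_\K$. On every $n$-cube $Q$, using the Poincaré inequality along the faces for the second term,
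\[
\fint_Q\eps^p|Dw|^p+\td(w,U)^p\le Ce(Q).
\]
Since $\E\,\eps^d\sum_Qe(Q)\le C\int_\Omega|DU|^p$, both $\int\td(w,U)^p$ and the volume of the bad cubes tend to $0$ in the mean.

If $Q$ is bad and $c_0$ is small, replacing $|DU|^p$ by $(|DU|^p-c_0\eps^{-p})_+$ in $e(Q)$ divides it by at most $2$. Hence
\[
\E\sum_{Q\text{ bad}}\int_Q|Dw|^p+|DU|^p\le C\int_\Omega(|DU|^p-c_0\eps^{-p})_+\to0 .
\]
Finally, $I$ is linear and $\E\|IU\|^p_{W^{1,p}}\le C\|U\|^p_{W^{1,p}}$. By density of smooth functions, $IU\to U$ in $W^{1,p}(\Omega')$ in the mean. As $\Pi_\N$ is smooth, the integral of $|Dw-DU|^p$ over the good cubes tends to $0$ in probability.
\end{proof}

\section{Upper estimate}\label{sec:upper}

\begin{proposition}\label{prop:upper}
If $T$ connects $u$ to $v$, then $\Eh(u,v)\le\int_\M|Du|^p+\Ms(T)$.
\end{proposition}

The proof rests on two constructions in the following setting. Let $L$ be a triangulation of a cube containing $\Omega$, and let $X\subset\Omega'$ be a union of $n$-simplices of $L$. Let $t$ be the function that is affine on the simplices of the barycentric subdivision, vanishes at the barycentres of the simplices of dimension at most $d-1$, and equals $1$ at the other barycentres. Then $t$ is comparable to $\dist(\cdot,L^{d-1})$, the set $\{t\le s\}$ has volume at most $Cs^{p+1}$, and $K:=X\cap\{t=1\}$ is a $p$-complex.

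The first construction removes singularities of codimension $p+1$, as in \cite{White86,HL}.

\begin{lemma}\label{lem:remove}
Let $p\ge1$. Let $w\colon X\setminus L^{d-1}\to\N$ be locally Lipschitz, with
\begin{equation}\label{eq:logbound}
|Dw|\le C(1+|\log t|)/t .
\end{equation}
If $V\in C(X,\N)$ and $w\simeq V$ on $K$, then $w$ is a strong limit in $W^{1,p}(X)$ of Lipschitz mappings homotopic to $V$.
\end{lemma}

\begin{proof}
A point with $0<t<1$ can be written uniquely as $(1-t)a+tb$, with $a\in L^{d-1}$ and $b\in K$ in its barycentric simplex. On $\{t\le1/2\}$ we have $|Da|\le C$ and $|Db|\le C/t$. Set $\Phi_s:=(1-s)a+sb$. The set $X\cap\{t\ge1/2\}$ retracts by deformation onto $K$. By the homotopy extension property, there is thus a Lipschitz mapping $F\simeq V$ on $X$ that equals $w$ on $\{t\ge1/2\}$.

For $0<s\le1/2$, let $\log\psi$ be affine on $[s/2,s]$, with $\psi(s/2)=1/2$ and $\psi(s)=s$. Define
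\[
W_s:=\begin{cases}w&\text{if }t\ge s,\\ w\circ\Phi_{\psi(t)}&\text{if }s/2\le t\le s,\\ F\circ\Phi_{t/s}&\text{if }t\le s/2.\end{cases}
\]
These mappings depend continuously on $s$, and $W_{1/2}\simeq F$. Since $|\psi'|\le C\psi|\log s|/s$, we have $|DW_s|\le C|\log s|^2/s$ on $\{t\le s\}$. The energy of $W_s$ on this set is at most $Cs|\log s|^{2p}$, which tends to $0$.
\end{proof}

The second construction inserts dipoles at the sharp cost.

\begin{lemma}\label{lem:insert}
Let $w$ be a section over $\Omega'$ that is nice off a subset of $L^{d-1}$. Let $A$ be a simplicial chain of $L$ with no simplex contained in $\partial X$, and let $\kappa$ be a continuous weight. For every $\delta>0$, there is a locally Lipschitz section $w'$ over $X\setminus L^{d-1}$ that satisfies \eqref{eq:logbound}, equals $w$ outside a set of measure $\delta$, and is such that $w'\cong w\ins A$ on $K$ and
\[
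\int_X\kappa|Dw'|^p\le\int_X\kappa|Dw|^p+\Ms_\kappa(A)+\delta .
\]
\end{lemma}

\begin{proof}
Let $\Delta\subset X$ be a simplex of $A$, with coefficient $\sigma$. Take orthonormal coordinates $(y,z)\in\R^d\times\R^p$ in which $\Delta\subset\{z=0\}$ has barycentre $0$. Let $1-\beta(y)$ be the gauge of $\Delta$, so that $\beta$ is comparable to $\dist(\cdot,\partial\Delta)$. Put $\zeta:=z/(\rho\beta(y))$. For small $\rho$, the lenses $\{y\in\operatorname{int}\Delta,\ |\zeta|\le2\}$ of the various simplices are disjoint and contained in $X$, and $t$ is comparable to $\beta$ on them.

Choose a Lipschitz representative $f\colon\mathbb B^p\to\tN$ of $\sigma$, equal to $w(0,0)$ on the boundary, whose energy is close to $|\sigma|$. For $\Lambda\ge1$, define on the lens
\[
w'(y,z):=\begin{cases}
w\bigl(y,2(1-1/|\zeta|)z\bigr)&\text{if }1\le|\zeta|\le2,\\
w(\pi(y,\xi),0)&\text{if }e^{-\Lambda}\le|\zeta|\le1,\\
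f(e^\Lambda\zeta)&\text{if }|\zeta|\le e^{-\Lambda},
\end{cases}
\]
where
\[
\xi:=\frac{\log(1/|\zeta|)}{\Lambda},\qquad\pi(y,\xi):=\frac{1-\beta(y)^{1-\xi}}{1-\beta(y)}\,y .
\]
Set $w':=w$ outside the lenses. The pieces match, and $w'$ is obtained from $w$ by inserting $\sigma$ in each normal disk. Hence $w'\cong w\ins A$ on $K$.

In the first region, $|Dw'|\le C/\beta$, so the energy there is at most $C\rho^p$. In the second region we have
\[
\beta(\pi)=\beta^{1-\xi},\quad|D_y\pi|\le C\beta^{-\xi},\quad|\partial_\xi\pi|\le C\beta^{1-\xi}|\log\beta|,\quad|D\xi|\le\frac C{\Lambda|z|}.
\]
Therefore $|Dw'|\le C/\beta+C|\log\beta|/(\Lambda|z|)$, and the energy there is at most $C\rho^p+C\Lambda^{1-p}\int_\Delta|\log\beta|^p$. In the third region, $|Dw'|\le(1+C\rho)\,e^\Lambda|Df|(e^\Lambda\zeta)/(\rho\beta)$. The weighted energy there is thus at most $\int_\Delta\kappa\cdot\int_{\mathbb B^p}|Df|^p+o(1)$ as $\rho\to0$. We take $\Lambda$ large and then $\rho$ small. The same pointwise bounds give \eqref{eq:logbound}.
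\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Set $U:=u\circ\Pi$ and $V:=v\circ\Pi$. Fix a continuous weight $\kappa$, a compact set $X_0\subset\Omega$ and $\delta>0$, and take $X_0\subset\Omega'\Subset\Omega$. We choose a grid for which Lemma~\ref{lem:deform} holds for $\Pi^{-1}T$, Lemma~\ref{lem:nice} holds for $U$, and Definition~\ref{def:connection} holds on $\K^p$. Then $w\ins P_\K(\Pi^{-1}T)\simeq V$ on $\K^p$. By deformation onto $\K^p$, this also holds off $S_\K$. Consequently $w\ins(A+R)\simeq V$ off $S_\K$.

Choose a polyhedron $X$ with $X_0\subset X\subset\Omega'$ whose boundary is in general position with respect to $A+R$. Choose $L$ so that $X$, $S_\K$ and the support of $A+R$ are subcomplexes. Lemmas~\ref{lem:insert} and~\ref{lem:remove} give a Lipschitz mapping $W\simeq V$ on $X$ such that, as $\delta\to0$,
\begin{equation}\label{eq:W}
\int_{X_0}|W-U|^p=o(1),\qquad\int_{X_0}\kappa|DW|^p\le\int_\Omega\kappa|DU|^p+\Ms_\kappa(\Pi^{-1}T)+o(1).
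\end{equation}

If $\M$ is closed, take $\kappa$ and $\Psi_a$ from Lemma~\ref{lem:tube}, with $X_0$ containing all the sets $\M+a$. We have $W\circ\Psi_a\simeq v$ and $U\circ\Psi_a=u$. For any $\lambda>0$, Lemma~\ref{lem:tube} and \eqref{eq:W} allow us to make
\[
\int_\M|D(W\circ\Psi_a)|^p+\lambda|W\circ\Psi_a-u|^p
\]
smaller than $\int_\M|Du|^p+\Ms(T)+1/\lambda$. We smooth $W\circ\Psi_a$ and let $\lambda\to\infty$.

If $\M$ has a boundary, take $\kappa=1$ and replace $\Psi_a$ by the flow $\Psi$, for a short time, of a smooth vector field transversal to $\partial\M$ and pointing inwards. Then $X_0:=\Psi(\M)\subset\Omega$, and $\Psi$ is $C^1$-close and homotopic to the identity. We conclude in the same way with $W\circ\Psi$.
\end{proof}

\section{Bubbling}

A \emph{group of sequences} is a countable group $G^*$ of germs at infinity of sequences $\sigma=(\sigma[j])_j$ in $G$, invariant under deck transformations, such that $|\sigma|:=\lim_j|\sigma[j]|$ exists and is finite for each $\sigma\in G^*$. It is a normed group with the same gap $\eta$, and it defines a local system $\G^*$. The following theorem is the counterpart of \cite[Theorem 5.1]{DVS} in codimension $p$.

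\begin{theorem}\label{thm:bubbling}
Let $\Omega'\Subset\Omega\subset\R^n$ be bounded open sets, with $2\le p<n$. Let $U$ be a $W^{1,p}$ section over $\Omega$. Let $V_j$ be Lipschitz sections with bounded energy such that $\td(V_j,U)\to0$ in $L^p_{\mathrm{loc}}$ and $|DV_j|^p\rightharpoonup\mu$ as measures in $\Omega$. After rotating the coordinates and extracting a subsequence, there are a group of sequences and a chain $T^*$ in $\Omega$ with coefficients in $\G^*$ such that:
\begin{enumerate}
\item[(i)] $\Ms_\kappa(T^*)\le\int\kappa\,d\mu-\int\kappa|DU|^p$ for every weight $\kappa$;
\item[(ii)] for every small rational $\eps$, almost every $h$ and all large $j$, the cochain $c_j=(T^*\cdot\K)[j]$ satisfies $U\ins c_j\cong V_j$ on $\K^p$, and its coboundary does not depend on $j$.
\end{enumerate}
\end{theorem}

The hypotheses of Theorem~\ref{thm:bubbling} are in force throughout this section.

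\subsection{Disparities on cubes}

A \emph{cube} is an affine mapping $Q\colon[0,1]^p\to\R^n$, possibly degenerate. It is \emph{rational} if it is injective and has rational coefficients. Translations $h$ always range over the set for which the cubes involved lie in $\Omega$. Elements of $\G$ over neighbouring cubes are compared by parallel transport. We write $o_j(h)$ for functions that tend to $0$ locally in measure.

On $\partial Q+h$, the function $\td(U,V_j)$ is bounded in $W^{1,p}$ and tends to $0$ in $L^p$, both in the mean over $h$. Since $\dim\partial Q<p$, Morrey's inequality shows that its supremum is $o_j(h)$. When this supremum is less than the injectivity radius of $\N$, we join $U$ to $V_j$ by geodesics on $\partial Q+h$ and define $c_j(Q+h)$ as the resulting difference class on $Q+h$. Otherwise we set $c_j(Q+h):=0$.

Outside sets of $h$ whose measure tends to $0$, $c_j$ is additive under subdivision and odd under change of orientation. Moreover, for every affine $(p+1)$-cube $R$,
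\begin{equation}\label{eq:cocycle}
c_j(\partial R+h)=-\mathbf s(R+h),
\end{equation}
where $\mathbf s(R+h)$ is the class of $U$ on $\partial R+h$. Indeed, $V_j$ extends to $R+h$.

\begin{lemma}\label{lem:basic}
If $Q$ is an injective cube, then
\begin{equation}\label{eq:sharp}
|c_j(Q+h)|\le\int_{Q+h}|DV_j|^p+C_Q\int_{Q+h}|DU|^p+o_j(h),
\end{equation}
where $C_Q$ depends only on the similarity class of $Q$. Moreover, there is a function $\omega$ with $\lim_{\ell\to0}\omega(\ell)=0$ such that, for every cube $Q$ of diameter at most $\ell$, every $k\in\mathbb N$ and every $|\xi|\le\ell/k$,
\begin{equation}\label{eq:equi}
|c_j(Q+h+\xi)-c_j(Q+h)|\le g_j(h)+o_j(h),\qquad\int g_j\le C\ell^p\bigl(1/k+\omega(\ell/k)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The geodesic homotopy, placed on a collar of width $s$, has energy at most
\[
Cs\int_{\partial Q+h}\bigl(|DU|^p+|DV_j|^p\bigr)+Cs^{1-p}\int_{\partial Q+h}\td(U,V_j)^p .
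\]
The infimum of this quantity over small $s$ is $o_j(h)$. Identify the plane of $Q+h$ conformally with a punctured sphere. Put $V_j$ on $Q+h$, and put the collar and $U$ on the complement by a bi-Lipschitz mapping. This proves \eqref{eq:sharp}. The same argument in the parameter cube gives, for any cube of diameter at most $\ell$,
\begin{equation}\label{eq:rough}
|c_j(Q+h)|\le C\ell^p\int_{[0,1]^p}\bigl(|DV_j|^p+|DU|^p\bigr)\circ(Q+h)+o_j(h).
\end{equation}
Similarly, if $R$ has diameter at most $\ell$ and $F$ runs over its $p$-faces,
\begin{equation}\label{eq:sbound}
|\mathbf s(R+h)|\le C\ell^p\sum_F\int_{[0,1]^p}|DU|^p\circ(F+h).
\end{equation}
By \eqref{eq:gap}, we can replace $|DU|^p$ in \eqref{eq:sbound} by $2(|DU|^p-c_0\ell^{-p})_+$, for a small constant $c_0$. Hence $\int|\mathbf s(R+h)|\,dh=o(\ell^p)$, uniformly in $R$.

Now divide $Q$ into $k^p$ equal cubes and apply \eqref{eq:cocycle} to the prisms that they sweep along $\xi$. Up to signs, the difference in \eqref{eq:equi} is a sum of $k^p$ values of $\mathbf s$ and $2pk^{p-1}$ values of $c_j$ on lateral faces. All these cubes have diameter at most $2\ell/k$. So \eqref{eq:equi} follows from \eqref{eq:rough} and the estimate on $\mathbf s$.
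\end{proof}

\subsection{The limiting cochain}

Let $\lambda$ be a finite measure and $Q$ an injective cube. We denote by $\lambda[Q+h]$ the density at $h$ of the absolutely continuous part of the measure
\[
\phi\mapsto\int\!\!\int_Q\phi(x-y)\,d\Hm^p(y)\,d\lambda(x).
\]
This quantity is additive in $\lambda$ and in $Q$, and $\int\lambda[Q+h]\,dh\le\Hm^p(Q)\lambda(\Omega)$.

The set where $\limsup_{r\to0}r^{-d}\mu(B_r(x))>0$ is $\sigma$-finite for $\Hm^d$ \cite[Theorem 6.9]{Mattila}. We split it into its rectifiable and purely unrectifiable parts and write
\[
\mu=\mu_{\mathrm r}+\mu_{\mathrm u}+\mu_0,\qquad\mu_{\mathrm r}=\Theta\,\Hm^d|_\Sigma .
\]
Here $\Sigma$ is countably rectifiable and $\Theta>0$. The measure $\mu_{\mathrm u}$ is carried by a $\sigma$-finite purely unrectifiable set, in which we include the $\Hm^d$-null part. The measure $\mu_0$ is carried by the points of zero density. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mattila}, the projection of the unrectifiable set along almost every $p$-plane is $\Hm^d$-null. We rotate the coordinates so that this holds along all rational planes. Then
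\begin{equation}\label{eq:BF}
\mu_{\mathrm u}[Q+h]=0\quad\text{for every rational cube $Q$ and almost every $h$.}
\end{equation}

\begin{lemma}\label{lem:limit}
Along a subsequence, there is a group of sequences such that, for every rational cube $Q$, the germ $c(Q+h):=(c_j(Q+h))_j$ belongs to $\G^*$ for almost every $h$ and is measurable in $h$. The function $c$ is additive, $c(\partial R+h)=0$ when $R$ is rational and $\mathbf s(R+h)=0$, and
\begin{equation}\label{eq:dom}
|c(Q+h)|\le\mu[Q+h].
\end{equation}
If $Q$ has diameter at most $\ell$ and $|\xi|\le\ell/k$, then
\begin{equation}\label{eq:transl}
\int|c(Q+h+\xi)-c(Q+h)|\,dh\le C\ell^p\bigl(1/k+\omega(\ell/k)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $Q$ and a compact $n$-cube $H$ of translations, and abbreviate $c_j(h)=c_j(Q+h)$. Let $h$ be uniform in $H$, and let $h'$ be uniform in the dyadic subcube of a given generation that contains $h$. By \eqref{eq:equi}, \eqref{eq:gap} and Fatou's lemma, the upper limit in $j$ of the probability that $c_j(h)\ne c_j(h')$ tends to $0$ as the generation grows. So for each $l$ there are functions $c_j^l$, constant on the dyadic cubes of a generation that depends only on $l$, such that
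\[
\limsup_{j\to\infty}|\{c_j\ne c_j^l\}|\le2^{-l}.
\]
For fixed $l$, there are finitely many possibilities for the set $\{c_j^l\ne c_j^{l+1}\}$. After a diagonal extraction, this set equals a fixed set $B_l$ for all $j\ge l$, with $|B_l|\le2^{1-l}$, and $|\{c_j\ne c_j^j\}|\le2^{1-j}$. By the Borel--Cantelli lemma, for almost every $h$ there is an $l$ such that $c_j(h)=c_j^j(h)=c_j^l(h)$ for all large $j$. Thus the germ is a measurable function of $h$ with countably many values.

We do this for countably many pairs $(Q,H)$. We also arrange that the errors $o_j$ and the exceptional sets attached to rational cubes disappear almost everywhere in the limit. The germs obtained and their images by deck transformations generate a countable group. Extract once more so that $|\sigma[j]|$ converges in $[0,\infty]$ for each of its elements. Let $G^*$ consist of the germs, along the final subsequence, for which the limit is finite.

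Fatou's lemma and \eqref{eq:sharp} give
\[
|c(Q+h)|\le\mu[Q+h]+C_Q\int_{Q+h}|DU|^p<\infty\quad\text{for almost every }h.
\]
Apply this to the subdivision of $Q$ into $k^p$ equal cubes. By \eqref{eq:gap}, the number of those on which $c\ne0$ is bounded independently of $k$. The integral of $|DU|^p$ over their union therefore tends to $0$, which proves \eqref{eq:dom}. Finally, \eqref{eq:transl} follows from \eqref{eq:equi} by Fatou's lemma.
\end{proof}

\subsection{Rectifiability}

We first show that the diffuse part of the energy carries no topology.

\begin{lemma}\label{lem:diffuse}
For every rational cube $Q$ and almost every $h$, $|c(Q+h)|\le4\mu_{\mathrm r}[Q+h]$.
\end{lemma}

\begin{proof}
Fix $s>0$ with $1/s\in\mathbb N$. By Egorov's theorem, $\mu_0=\mu'+\mu''$, where $\mu''(\Omega)\le s$ and $\sup_x\mu'(B_r(x))=o(r^d)$. Divide $Q$ into equal cubes $Q'$ of diameter $r$, and let $\xi$ be uniform in $B_{sr}$. If $r$ is small, then for all $Q'$ and $h$,
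\[
\E\,\mu'[Q'+h+\xi]\le C(sr)^{-d}\sup_x\mu'(B_{2r}(x))\le\eta/4 .
\]
So $\mu'[Q'+h+\xi]\le\eta/2$ with probability at least $1/2$. For such $\xi$, \eqref{eq:dom}, \eqref{eq:BF} and \eqref{eq:gap} give $|c(Q'+h+\xi)|\le2(\mu_{\mathrm r}+\mu'')[Q'+h+\xi]$. Averaging over these $\xi$, we obtain
\[
|c(Q'+h)|\le2\,\E|c(Q'+h+\xi)-c(Q'+h)|+4\,\E(\mu_{\mathrm r}+\mu'')[Q'+h+\xi].
\]
We sum over $Q'$, integrate over a compact set of translations and use \eqref{eq:transl}:
\[
\int\bigl(|c(Q+h)|-4\,\E\,\mu_{\mathrm r}[Q+h+\xi]\bigr)_+dh\le C_Q\bigl(s+\omega(sr)\bigr).
\]
As $r\to0$, $\E\,\mu_{\mathrm r}[Q+h+\xi]$ tends to $\mu_{\mathrm r}[Q+h]$ in $L^1_{\mathrm{loc}}$. It remains to let $s\to0$.
\end{proof}

\begin{lemma}\label{lem:rect}
There is a chain $T^*=(\Sigma,\theta)$ with coefficients in $\G^*$ such that $|\theta|\le\Theta$, and $c(Q+h)=T^*\cdot(Q+h)$ for every rational cube $Q$ and almost every $h$.
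\end{lemma}

\begin{proof}
\emph{Step 1: one direction.} Fix a rational cube $Q$, which we may assume to be linear. Let $J_Q(x)$ be the Jacobian of the orthogonal projection of $T_x\Sigma$ along the plane of $Q$. By the area formula, for almost every $h$,
\[
\mu_{\mathrm r}[Q+h]=\sum_{x\in\Sigma\cap(Q+h)}\frac{\Theta(x)}{J_Q(x)}<\infty ,
\]
and none of these points lies on the boundary of a dyadic subcube of $Q+h$. The same formula holds for each dyadic subcube.

By additivity, Lemma~\ref{lem:diffuse} and \eqref{eq:gap}, $c$ takes one and the same value $\theta_Q(x,h)$ on all sufficiently small dyadic subcubes that contain $x$. Moreover $|\theta_Q(x,h)|\le4\Theta(x)/J_Q(x)$. Choose finitely many points such that the others contribute less than $\eta/4$ to the sum above, and subdivide finely. The subcubes that contain none of the chosen points contribute nothing to $c$, so that $c(Q+h)=\sum_x\theta_Q(x,h)$.

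The value $\theta_Q(x,x+z)$ depends only on the small cubes of the dyadic lattice based at $x+z$. It is thus defined for almost every $x\in\Sigma$ with $J_Q(x)>0$ and almost every $z$ in the plane of $Q$. It is measurable, and invariant under a dense group of translations in $z$. Hence it equals some $\theta_Q(x)$ for almost every $z$. We conclude that, for every $i\ge0$ and almost every $h$,
\begin{equation}\label{eq:slices}
c(2^{-i}Q+h)=\sum_{x\in\Sigma\cap(2^{-i}Q+h)}\theta_Q(x).
\end{equation}

\emph{Step 2: blow-up.} By the standard density theorems, $\Hm^d$-almost every $x\in\Sigma$, with tangent plane $P$, has the following properties as $\rho=2^{-i}\to0$.
\begin{itemize}
\item The measures $\rho^{-d}\mu(x+\rho\,\cdot)$ converge to $\Theta(x)\Hm^d|_P$.
\item We have $\rho^{-d}\int_{B_\rho(x)}|DU|^p\to0$.
\item For each rational $Q$ transversal to $P$, $x$ is a density point, in a $C^1$ submanifold, of a set $\Gamma\subset\Sigma$ on which $\theta_Q=\theta_Q(x)$. The restriction of $\mu$ to $\Omega\setminus\Gamma$ has zero $d$-density at $x$.
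\end{itemize}
Consider the function $h\mapsto c(x+\rho(Q+h))$ for a rational $Q$. On the set where $Q+h$ misses $P$, it tends to $0$ locally in measure, by \eqref{eq:dom}. If $Q$ is transversal to $P$, it tends in measure to $\theta_Q(x)$ on the set where $Q+h$ meets $P$. Indeed, for most such $h$ the sum \eqref{eq:slices} has exactly one point in $\Gamma$, while the other terms are small in the mean. Integrating \eqref{eq:dom} against a test function supported in that set, we also get
\begin{equation}\label{eq:thetabound}
|\theta_Q(x)|\le\Theta(x)/J_Q(x).
\end{equation}
Finally, by \eqref{eq:sbound}, $c(x+\rho(\partial R+h))\to0$ locally in measure for every rational $(p+1)$-cube $R$.

\emph{Step 3: changing direction.} Orient $\R^n/P$. Let $Q$ and $Q'$ be rational cubes with edges $(a_1,\dots,a_{p-1},b)$ and $(a_1,\dots,a_{p-1},b')$, both positive modulo $P$. Assume that these $p+1$ vectors span a nondegenerate cube $R$. There is an open set of $h$ for which $P$ meets $\partial R+h$ only in $Q+h$ and $Q'+h$: let $P$ pass near the centre of their common face, on the side of $b$ and $b'$. These two faces appear in $\partial R$ with opposite signs. Step 2 therefore gives $\theta_Q(x)=\theta_{Q'}(x)$. The same argument applies when any other edge is changed.

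The frames that are positive modulo $P$ form a connected open subset of $(\R^n)^p$. Since $n>p$, any two rational ones are joined by finitely many changes of this kind. So $\theta_Q(x)$ has the same value $\theta(x)$ for all positive rational $Q$, and the value $-\theta(x)$ for the negative ones. Letting $Q$ approach the normal plane in \eqref{eq:thetabound} gives $|\theta|\le\Theta$. Now \eqref{eq:slices} is the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubbling}]
By lower semicontinuity, $\mu\ge|DU|^p$. Since $\mu_{\mathrm r}$ is singular with respect to the Lebesgue measure, $\mu_{\mathrm r}\le\mu-|DU|^p$. So (i) follows from Lemma~\ref{lem:rect}. A grid of rational size has finitely many faces, all translates of rational cubes. Hence, for almost every $h$ and all large $j$, $(T^*\cdot\K)[j]$ is the difference cochain of $U$ and $V_j$. Together with \eqref{eq:cocycle}, this gives (ii).
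\end{proof}

\section{Lower estimate}

We now replace $T^*$ by a chain with coefficients in $\G$. The idea is to freeze each scale of $T^*$ at its own index $j$. This respects the singularities of $U$, because the coboundary in Theorem~\ref{thm:bubbling}(ii) does not depend on $j$.

\begin{proposition}\label{prop:telescope}
Under the hypotheses of Theorem~\ref{thm:bubbling}, let $\kappa$ be a weight and $\delta>0$. There are an index $j_0$, sections $w_l$ over $\Omega'$ that are nice off sets $S_l$, and polyhedral chains $T_l$ with coefficients in $\G$, such that $w_l\ins T_l\cong V_{j_0}$ off $S_l$ for all $l\ge1$, and
\begin{gather*}
\sum_l\int_{\Omega'}|Dw_l-DU|^p+\td(w_l,U)^p<\infty,\qquad\sum_l\Ms(T_{l+1}-T_l)\le\delta,\\
\Ms_\kappa(T_1)\le\int\kappa\,d\mu-\int\kappa|DU|^p+\delta .
\end{gather*}
\end{proposition}

\begin{proof}
Let $\delta_l:=2^{-l}\delta'$, with $\delta'$ small. Let $A_l$ be given by Lemma~\ref{lem:deform} for $T^*$ and $\delta_l$. Choose a grid $\K_l$ of rational size on which Theorem~\ref{thm:bubbling}(ii) holds, Lemma~\ref{lem:nice} provides a section $w_l$ with error $\delta_l$, and the conclusion of Lemma~\ref{lem:deform} holds for $A_l$ and, if $l\ge2$, for $A_{l-1}$. Set $P_l:=P_{\K_l}T^*$ and $P_0:=0$. Comparing both $P_l$ and $P_{l+1}$ with $A_l$, we find polyhedral chains $B_l$ such that
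\[
P_{l+1}-P_l\sim B_l,\qquad\Ms_\kappa(B_0)\le\Ms_\kappa(T^*)+C\delta',\qquad\Ms(B_l)\le2\delta_l\quad(l\ge1).
\]

Each of these relations involves finitely many coefficients. We can therefore choose $j_0<j_1<\cdots$ such that the following holds for $j\ge j_l$. First, $P_{l+1}[j]-P_l[j]\sim B_l[j]$. Second, $B_l[j]$ satisfies the mass bound of $B_l$ up to an additional $\delta_l$. Third, Theorem~\ref{thm:bubbling}(ii) holds on $\K_{l+1}$. Define
\[
T_l:=\sum_{i=0}^{l-1}B_i[j_i].
\]
The mass estimates follow from Theorem~\ref{thm:bubbling}(i) if $\delta'$ is small. Summation by parts gives
\[
T_l\sim P_l[j_{l-1}]+\sum_{i=1}^{l-1}Z_i,\qquad Z_i:=P_i[j_{i-1}]-P_i[j_i].
\]

By Theorem~\ref{thm:bubbling}(ii), $Z_i$ is dual to a cocycle of $\K_i$, and $V_{j_i}\ins Z_i\cong V_{j_{i-1}}$ on $\K_i^p$. Every mapping of a $p$-complex into $\Omega'$ can be deformed into $\K_i^p$, so this homotopy holds on all $p$-complexes in $\Omega'$. Likewise $w_l\ins P_l[j_{l-1}]\cong V_{j_{l-1}}$ on $\K_l^p$, and hence off $S_l:=S_{\K_l}$. Therefore, off $S_l$,
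\[
w_l\ins T_l\cong V_{j_{l-1}}\ins Z_{l-1}\ins\cdots\ins Z_1\cong V_{j_0}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lower}
Let $v_j\in C^\infty(\M,\N)$ converge almost everywhere to $u$, with $\int_\M|Dv_j|^p\to e<\infty$. For every $\delta>0$, there are an index $j_0$ and a chain $T$ connecting $u$ to $v_{j_0}$ such that
\[
\Ms(T)\le e-\int_\M|Du|^p+\delta .
\]
\end{proposition}

\begin{proof}
Suppose first that $\M$ is closed. Take $\kappa$ and $\Psi_a$ from Lemma~\ref{lem:tube}, with $\Omega'$ containing $\operatorname{spt}\kappa$ and all the sets $\M+a$. By Lemma~\ref{lem:lift}, Proposition~\ref{prop:telescope} applies to $U=u\circ\Pi$ and to a subsequence of $V_j=v_j\circ\Pi$.

For almost every $a$, $\Psi_a$ is transversal to all the faces of the $S_l$ and the $T_l$, and $u_l:=w_l\circ\Psi_a$ converges strongly to $u$. Take the parameter in Lemma~\ref{lem:tube} small, and then the one in Proposition~\ref{prop:telescope} small. We can then choose $a$ so that moreover
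\[
\Ms(\Psi_a^{-1}T_1)+\sum_l\Ms\bigl(\Psi_a^{-1}(T_{l+1}-T_l)\bigr)\le e-\int_\M|Du|^p+\delta .
\]
Thus the chains $T_l':=\Psi_a^{-1}T_l$ converge in mass to a chain $T$ that satisfies the required bound.

Let $\gamma$ be as in Definition~\ref{def:connection}. For almost every $h$, $\gamma_h$ avoids the sets $\Psi_a^{-1}(S_l)$, which have codimension at least $p+1$. Hence $(u_l\circ\gamma_h)\ins(T_l'\cdot\gamma_h)\simeq v_{j_0}\circ\gamma_h$ for every $l$. Along a subsequence and for almost every $h$, $u_l\circ\gamma_h$ converges strongly to $u\circ\gamma_h$, and $T_l'\cdot\gamma_h=T\cdot\gamma_h$ for large $l$, by \eqref{eq:count} and \eqref{eq:gap}. By stability of homotopy classes, $T$ connects $u$ to $v_{j_0}$.

Suppose now that $\M=\overline D$ has a boundary. We extend $v_j$ and $u$ to a collar neighbourhood of $\overline D$ by a bi-Lipschitz reflection, for instance along the flow of a transversal vector field. The energies remain bounded. We apply Proposition~\ref{prop:telescope} in this neighbourhood, with $\Omega'=D$ and $\kappa=\mathbf 1_D$. Since $D$ is open, $\mu(D)\le e$. The restrictions of the $T_l$ to $D$ converge in mass, and we conclude as above with $u_l=w_l$.
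\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:relaxed} for $p\ge2$]
Proposition~\ref{prop:upper} gives the upper bound in Theorem~\ref{thm:main}. Proposition~\ref{prop:lower} gives the lower bound, since a chain that connects $u$ to $v_{j_0}$ connects it to every mapping homotopic to $v_{j_0}$. Proposition~\ref{prop:lower} does not require the $v_j$ to be homotopic to each other. Hence
\[
\Er(u)\ge\int_\M|Du|^p+\inf_v\Ed(u,v)=\inf_v\Eh(u,v)\ge\Er(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If a connection exists, apply Definition~\ref{def:connection} to the $(p-1)$-skeleton. Conversely, by the homotopy extension property we may assume that $v$ is continuous and equals $u$ on the $(p-1)$-skeleton. This skeleton contains the $1$-skeleton, so $v$ lifts to a section of $E_u$ that agrees with $u$ there. Their difference cochain is a cocycle. Let $T$ be the dual cycle in the dual cell decomposition, which has finite mass. Then $u\ins T\cong v$ on the $p$-skeleton, and therefore on every $p$-complex.
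\end{proof}

\begin{remark}\label{rem:CO}
Consider the setting of \cite{CO26} with $p\ge2$: the domain has dimension $p+1$ and $\G$ is constant. The singular set $\mathbf S(u)$ defined there depends continuously on $u\in W^{1,p}$. In Proposition~\ref{prop:telescope}, $w_l\ins T_l$ is null-homotopic on small spheres, so $\mathbf S(w_l)=\pm\partial T_l$. Since the $T_l$ converge in mass, $\mathbf S(u)$ is a flat chain whenever $\Er(u)<\infty$, with flat norm at most $\Er(u)-\int|Du|^p$. This removes the Orlicz integrability assumption made for that conclusion in \cite{CO26}.
\end{remark}

\section{The exponent one}\label{sec:one}

When $p=1$, the cost of a loop depends on its basepoint, and $u$ need not have a Sobolev lifting. We use the bundle $E_v$ instead. A \emph{lifting} of $u$ is now a section $\tilde u$ of $E_v$ that projects to $u$ and has bounded variation with respect to $\td$. By \cite{Ambrosio,CO20}, it has a rectifiable jump set $J$ with traces $\tilde u^\pm$, it has no Cantor part, and its approximate gradient satisfies $|\nabla\tilde u|=|Du|$. We set
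\begin{equation}\label{eq:disp1}
\mathcal J_{\tilde u}:=\td(\tilde u^+,\tilde u^-)\,\Hm^{m-1}|_J,\qquad\mathfrak E^{1,1}_{\mathrm{disp}}(u,v):=\inf_{\tilde u}\mathcal J_{\tilde u}(\M).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:relaxed} for $p=1$]
\emph{Lower bound.} Let $v_j\to u$ with $|Dv_j|\rightharpoonup\mu$. By Lemma~\ref{lem:lift}, along a subsequence, the $v_j$ converge as sections of a fixed bundle $E_{v_{j_0}}$ to a lifting $\tilde u$. This bundle is isomorphic to $E_v$ if $v_{j_0}\simeq v$. Lower semicontinuity gives $\mu\ge|Du|$. Applied locally to the functions $\td(v_j,b)$, with $b$ in a countable dense set, it gives $\mu\ge\mathcal J_{\tilde u}$. These two measures are mutually singular, so $\mu\ge|Du|+\mathcal J_{\tilde u}$. This proves the lower bounds in both theorems.

\emph{Upper bound.} Let $\tilde u$ be a lifting, and set $U:=u\circ\Pi$ and $\widetilde U:=\tilde u\circ\Pi$. Fix a continuous weight $\kappa$ and $\delta>0$.

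We first remove most of the jump. At almost every jump point, the blow-ups of $\widetilde U$ converge in $L^1$ to a pure jump across a hyperplane. By Vitali's covering theorem, all but an arbitrarily small part of $\mathcal J_{\widetilde U}$ is covered by finitely many disjoint small balls $B$ with two properties. The pure jump has mass close to $\mathcal J_{\widetilde U}(B)$ in $B$. Its $L^1$ distance to $\widetilde U$ on $\partial B$ is an arbitrarily small multiple of $\mathcal J_{\widetilde U}(B)$. In each ball, we replace $\widetilde U$ by the section that passes from one trace to the other along a minimizing geodesic, across a thin slab. We obtain a section $U'$ of bounded variation, without Cantor part, such that
\[
\int\kappa|\nabla U'|\le\int\kappa|DU|+\int\kappa\,d\mathcal J_{\widetilde U}+\delta,\qquad\mathcal J_{U'}(\Omega)\le\delta,\qquad\int|U'-U|\le\delta .
\]

We now repeat the construction of Lemma~\ref{lem:nice} for $U'$. Let $e(F)$ be the sum, over the edges of $F$, of the distances $\td$ between the values of $U'$ at their ends. On good faces we use the lifting of $\Pi_\N\circ IU'$. On bad edges we use minimizing geodesics, and on the other bad faces homogeneous extensions. This defines a section $w$ that is nice off $S_\K$, and whose projection tends to that of $U'$ in $L^1(\Omega')$ in probability.

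The expected energy of the bad cubes is at most $C\int(|\nabla U'|-c_0/\eps)_++C\delta$. On the good cubes, $\Pi_\N$ increases the gradient by a factor of at most $1+C\eta_0$. Moreover, $D(IU')$ is obtained from the derivative of the projection of $U'$ by averaging over edges. In the mean, this linear operation is bounded on measures and tends strongly to the identity on $L^1$. Therefore
\[
\limsup_{\eps\to0}\E\int_{\Omega'}\kappa|Dw|\le(1+C\eta_0)\int\kappa|\nabla U'|+C\delta,
\]
where $C$ is independent of $\eta_0$ and $\delta$.

Since $\tN$ is simply connected, any two sections over a $1$-complex are homotopic. Lemma~\ref{lem:remove} thus applies to $w$ and $v\circ\Pi$. Letting $\eta_0$ and $\delta$ be small, we obtain \eqref{eq:W} with $\int\kappa\,d\mathcal J_{\widetilde U}$ in place of $\Ms_\kappa(\Pi^{-1}T)$. The coarea argument of Lemma~\ref{lem:tube}(i) applies equally to this integral, and we return to $\M$ as in the proof of Proposition~\ref{prop:upper}.
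\end{proof}

\begin{thebibliography}{99}
\bibitem{Ambrosio} L. Ambrosio, \emph{Metric space valued functions of bounded variation}, Ann. Scuola Norm. Sup. Pisa (4) 17 (1990), 439--478.
\bibitem{Bethuel91} F. Bethuel, \emph{The approximation problem for Sobolev maps between two manifolds}, Acta Math. 167 (1991), 153--206.
\bibitem{Bethuel20} F. Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. 219 (2020), 507--651.
\bibitem{BBC} F. Bethuel, H. Brezis and J.-M. Coron, \emph{Relaxed energies for harmonic maps}, Variational methods (Paris, 1988), Birkhäuser, 1990, 37--52.
\bibitem{BC} F. Bethuel and D. Chiron, \emph{Some questions related to the lifting problem in Sobolev spaces}, Contemp. Math. 446 (2007), 125--152.
\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.
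\bibitem{BL} H. Brezis and Y. Li, \emph{Topology and Sobolev spaces}, J. Funct. Anal. 183 (2001), 321--369.
\bibitem{CO20} G. Canevari and G. Orlandi, \emph{Lifting for manifold-valued maps of bounded variation}, J. Funct. Anal. 278 (2020); arXiv:1907.06395.
\bibitem{CO26} G. Canevari and G. Orlandi, \emph{Topological point singularities of manifold-valued maps and approximability by smooth maps}, arXiv:2605.28622.
\bibitem{DVS2} A. Detaille and J. Van Schaftingen, \emph{Analytical obstructions to the weak approximation of Sobolev mappings into manifolds}, arXiv:2412.12889.
\bibitem{DVS} A. Detaille and J. Van Schaftingen, \emph{Heterotopic energy for Sobolev mappings}, arXiv preprint, June 2025.
\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{FI} R. L. Frank and P. Ivanisvili, \emph{The distance between homotopy classes of Sobolev maps on spheres}, arXiv:2606.29382.
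\bibitem{GMM} M. Giaquinta, G. Modica and D. Mucci, \emph{The relaxed Dirichlet energy of manifold constrained mappings}, Adv. Calc. Var. 1 (2008), 1--51.
\bibitem{GMS} M. Giaquinta, G. Modica and J. Sou\v cek, \emph{Cartesian currents in the calculus of variations II}, Springer, 1998.
\bibitem{GM05} M. Giaquinta and D. Mucci, \emph{The relaxed Dirichlet energy of mappings into a manifold}, Calc. Var. 24 (2005), 155--166.
\bibitem{GM06} M. Giaquinta and D. Mucci, \emph{The BV-energy of maps into a manifold: relaxation and density results}, Ann. Sc. Norm. Super. Pisa (5) 5 (2006), 483--548.
\bibitem{HL} F. Hang and F. Lin, \emph{Topology of Sobolev mappings II}, Acta Math. 191 (2003), 55--107.
\bibitem{HR03} R. Hardt and T. Rivière, \emph{Connecting topological Hopf singularities}, Ann. Sc. Norm. Super. Pisa (5) 2 (2003), 287--344.
\bibitem{HR08} R. Hardt and T. Rivière, \emph{Connecting rational homotopy type singularities}, Acta Math. 200 (2008), 15--83.
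\bibitem{Mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{Mucci} D. Mucci, \emph{The relaxed $p$-energy of manifold constrained mappings}, Rend. Circ. Mat. Palermo 74 (2025).
\bibitem{PR} M. R. Pakzad and T. Rivière, \emph{Weak density of smooth maps for the Dirichlet energy between manifolds}, Geom. Funct. Anal. 13 (2003), 223--257.
\bibitem{Riviere} T. Rivière, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. 6 (1998), 427--483.
\bibitem{Steenrod} N. Steenrod, \emph{The topology of fibre bundles}, Princeton University Press, 1951.
\bibitem{VS14} J. Van Schaftingen, \emph{Approximation in Sobolev spaces by piecewise affine interpolation}, J. Math. Anal. Appl. 420 (2014), 40--47.
\bibitem{White86} B. White, \emph{Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. 23 (1986), 127--142.
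\bibitem{White88} B. White, \emph{Homotopy classes in Sobolev spaces and the existence of energy minimizing maps}, Acta Math. 160 (1988), 1--17.
\bibitem{White99} B. White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999), 255--271.
\end{thebibliography}

\end{document}
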